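\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ST}{\mathcal{S}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\leqT}{\leq_{\mathrm{T}}}
\newcommand{\equivT}{\equiv_{\mathrm{T}}}
\newcommand{\leqSW}{\leq_{\mathrm{sW}}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\RC}{\mathsf{RC}}
\newcommand{\JD}{\mathsf{JD}}
\newcommand{\PH}{\mathsf{D}}
\newcommand{\RWKL}{\mathsf{RWKL}}
\newcommand{\SRT}{\mathsf{SRT}}
\newcommand{\RT}{\mathsf{RT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

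\title{Ramsey-Type Choice and the\\ Jumps of Homogeneous Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Low Basis Theorem, the halting problem suffices to solve a computable
instance of closed choice on Cantor space and to compute the Turing jump of
the solution. We determine what replaces this theorem for the pigeonhole
principle for limit computable colorings, that is, for the stable Ramsey
theorem for pairs. The cost of finding the jump of a homogeneous set is exactly
Ramsey-type choice relative to the halting problem. This is a weak form of
closed choice that only asks for infinitely many positions on which some member
of a closed set is constant. We prove the same characterization for $n$-th
jumps and $\Delta^0_{n+1}$ colorings, for all $n\geq1$ and any finite number of
colors. As one main consequence we obtain a $\Delta^0_2$ set such that every
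infinite $\Delta^0_2$ subset of it or of its complement is high. This answers in
the negative the question of Hirschfeldt, Jockusch, Kjos-Hanssen, Lempp and
Slaman whether such a subset can always be chosen low$_2$. We also classify the
$n$-th jump ideals of the countable $\omega$-models of the $\Delta^0_{n+1}$
pigeonhole principle. For $n=1$ the classification reduces the Monin--Patey
separation of $\SRT^2_2$ from $\RT^2_2$ to a theorem of Liu, and it yields an
analogue of this separation on every finite level.

\medskip\noindent
\emph{Keywords:} Low Basis Theorem, closed choice, Ramsey's theorem,
Turing jump, Weihrauch reducibility.
\end{abstract}

\section{Introduction}

This paper revolves around a single task:

\begin{quote}
Given a coloring of the natural numbers that is only known in the limit, find
an infinite set of one color, together with its Turing jump.
\end{quote}

For closed choice on Cantor space the analogous task is well understood.
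Jockusch and Soare \cite{JS72} proved that every non-empty co-c.e.\ closed set
has a low member. Brattka, de Brecht and Pauly \cite{BBP12} proved the uniform
statement that the jump of a member is limit computable from a description of
the set.

Limit computable colorings behave differently. Finding their homogeneous sets
is the content of the stable Ramsey theorem for pairs $\SRT^2_2$ \cite{CJS01},
and the search for the right basis theorem has shaped much of the work on this
principle. Call an infinite subset of a $\Delta^0_2$ set or of its complement a
\emph{solution}. The following results are known.

\begin{itemize}
\item There need not be a low solution. Downey, Hirschfeldt, Lempp and Solomon
\cite{DHLS01} proved this with an infinite injury construction.
\item Every degree that is PA relative to $\emptyset'$ computes the jump of a
solution, and so there is always a low$_2$ solution. This is due to Cholak,
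Jockusch and Slaman \cite{CJS01}; see \cite{IY26} for recent versions in
first-order arithmetic.
\item There is always an incomplete $\Delta^0_2$ solution, by a theorem of
Hirschfeldt, Jockusch, Kjos-Hanssen, Lempp and Slaman \cite{HJKLS08}.
\item There is always a solution whose jump is not PA relative to $\emptyset'$.
Monin and Patey \cite{MP21a} proved this in order to separate $\SRT^2_2$ from
Ramsey's theorem for pairs $\RT^2_2$ in $\omega$-models.
\end{itemize}

Thus $\emptyset'$ is too weak to compute the jump of a solution, and full closed
choice relative to $\emptyset'$ is more than one needs. It was also left open
in \cite{HJKLS08} whether there is always a solution that is both $\Delta^0_2$
and low$_2$ (see also \cite[Chapter~6]{Hir15}).

We show that the exact requirement is a partial form of closed choice relative
to $\emptyset'$, namely the Ramsey-type K\H{o}nig's lemma of Flood \cite{Flo12}.
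Every $\Delta^0_2$ coloring can be translated into an instance of this problem
whose solutions, joined with $\emptyset'$, compute jumps of homogeneous sets.
Conversely, every instance can be translated into a $\Delta^0_2$ coloring such
that the jump of each homogeneous set solves the instance. Our Jump
Theorem~\ref{thm:jump} establishes these translations on all finite levels of
the arithmetical hierarchy.

The second translation answers the question from \cite{HJKLS08} in a strong
way: there is a $\Delta^0_2$ set all of whose $\Delta^0_2$ solutions are high
(Corollary~\ref{cor:high}). The first translation is built on the Uniform Low
Basis Theorem, and for the first jump it is a Weihrauch reduction. Together they
determine which ideals are generated by the jumps in $\omega$-models of
$\SRT^2_2$ (Theorem~\ref{thm:ideals}). No priority argument is needed, and the
theorems of \cite{DHLS01} and \cite{MP21a} receive short new proofs, the second
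one from a theorem of Liu \cite{Liu12}.

\section{Colorings and Ramsey-Type Choice}

In this section we fix our notation and state the results that we use without
proof. Throughout, $k\geq2$ is identified with $\{0,\dots,k-1\}$, and elements
of $k^\IN$ are called \emph{colorings}. Sets of numbers are identified with
elements of $2^\IN$. Oracles can be sets or functions, and $Z^{(n)}$ is the
$n$-th jump of $Z$, with $Z^{(0)}=Z$. The $\Delta^0_{n+1}$ colorings are the
$\emptyset^{(n)}$-computable ones. A set $G$ is \emph{low$_n$} if
$G^{(n)}\leqT\emptyset^{(n)}$ and \emph{high} if $\emptyset''\leqT G'$.

A set $P\subseteq k^\IN$ is \emph{$D$-co-c.e.\ closed} if its complement is the
union of a $D$-c.e.\ set of cylinders, or equivalently, if $P$ is the set of
paths of a $D$-computable tree. By compactness, $D'$ decides uniformly whether
such a set is empty, and it computes a member if there is one. An oracle is
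\emph{PA relative to $D$} if it computes a member of each non-empty
$D$-co-c.e.\ closed subset of $2^\IN$. A total function $g$ is \emph{diagonally
non-computable relative to $D$} if $g(e)\neq\varphi^D_e(e)$ whenever the
right-hand side is defined.

\begin{definition}[Homogeneous sets]
Let $I\subseteq k$. A set $G\subseteq\IN$ is \emph{$I$-homogeneous} for a
coloring $a$ if $G$ is infinite and $a(G)\subseteq I$. It is $I$-homogeneous
for a closed set $P\subseteq k^\IN$ if it is $I$-homogeneous for some $f\in P$.
In both cases we say \emph{$\ell$-homogeneous} if this holds for some $I$ with
$|I|\leq\ell$, and \emph{homogeneous} if $\ell=1$.
\end{definition}

Closed choice asks for a member of $P$. The next problem asks for much less.
As in \cite{BBP12}, we write $\mathcal{A}_-(X)$ for the closed subsets of $X$,
represented by enumerations of their complements.

\begin{definition}[Ramsey-type choice]
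The problem $\RC_k:\subseteq\mathcal{A}_-(k^\IN)\rightrightarrows k\times2^\IN$
maps each non-empty closed set $P$ to the set of all pairs $(i,H)$ such that
$H$ is $\{i\}$-homogeneous for $P$.
\end{definition}

For $k=2$ this is Flood's principle $\RWKL$ \cite{Flo12}, written as a choice
problem. Our first tool is \cite[Theorem~8.3]{BBP12}, applied to the closed set
$\{V\}\times Q$.

\begin{fact}[Uniform Low Basis Theorem]\label{fact:low}
There is a Turing functional that, given $V'$ and an index of a non-empty
$V$-co-c.e.\ closed set $Q\subseteq k^\IN$, computes $(V\oplus c)'$ for some
$c\in Q$.
\end{fact}

A \emph{Turing ideal} is a non-empty family of sets that is closed under joins
and downwards under $\leqT$. It is a \emph{Scott set} if, for each of its
members $D$, it meets every non-empty $D$-co-c.e.\ closed subset of $2^\IN$.
The following is a standard consequence of the Low Basis Theorem
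(see \cite[Section~VIII.2]{Sim09}).

\begin{fact}[Low Scott sets]\label{fact:scott}
For every $V$ there is a set $L$ with $L'\equivT V'$ whose columns
$L_0,L_1,\dots$ form a Scott set that contains $V$.
\end{fact}

The remaining facts are only needed for the applications. They are the
relativized forms of Arslanov's criterion (see \cite{JLSS89}), of Friedberg's
theorem \cite{Fri57} applied $n$ times, and of the main theorem of \cite{Liu12}.

\begin{fact}[Completeness criterion]\label{fact:arslanov}
If $D\leqT X$, the set $X$ is c.e.\ in $D$, and $X$ computes a function that is
diagonally non-computable relative to $D$, then $X\equivT D'$.
\end{fact}

\begin{fact}[Jump inversion]\label{fact:friedberg}
If $Z^{(n)}\leqT D$, then there is an $X$ with $Z\leqT X$ and
$X^{(n)}\equivT D$.
\end{fact}

\begin{fact}[Liu's theorem]\label{fact:liu}
Let $D\leqT C$, where $C$ is not PA relative to $D$. Then every $f\in2^\IN$ has
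a homogeneous set $H$ such that $H\oplus C$ is not PA relative to $D$.
\end{fact}

\section{Coding and High Solutions}

We begin with the lower bound. A closed set that is co-c.e.\ in the halting
problem contains all cluster points of a suitable computable sequence of
colorings $F_y$. This observation goes back to the analysis of cohesive sets
\cite{JS93} and of the Bolzano--Weierstrass theorem \cite{BGM12}. The new step
is to color $y$ with the value of $F_y$ at the first position where the stage
$y$ approximation of the halting problem is wrong. A homogeneous set must then
either expose these errors or settle infinitely many positions of the sequence.

\begin{theorem}[Coding]\label{thm:coding}
Let $P\subseteq k^\IN$ be non-empty and $V'$-co-c.e.\ closed. There is a
$V'$-computable coloring $a$ such that for every $I\subseteq k$ and every set
$G$ that is $I$-homogeneous for $a$, at least one of the following holds:
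\begin{enumerate}
\item $V'\leqT G\oplus V$,
\item $(G\oplus V)'$ computes a set that is $I$-homogeneous for $P$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $K:=V'$ and let $T$ be a $K$-computable tree whose set of paths is $P$. By
the Limit Lemma there are $V$-computable sequences of sets $(K_y)_{y\in\IN}$ and
$(T_y)_{y\in\IN}$ that converge pointwise to $K$ and $T$. We can assume that
each $T_y$ contains the empty word. Among the words over $k$ of length at most
$y$ that have all their prefixes in $T_y$, let $w_y$ be the lexicographically
first one of maximal length. Put $F_y:=w_y000\dots$ The sequence $(F_y)$ is
$V$-computable. Since $T$ has words of every length, we obtain
\begin{equation}\label{eq:cluster}
\text{for each $m$, we have $F_y\rest m\in T$ for almost all $y$.}
\end{equation}
Let $d(y)$ be the least $j\leq y$ with $K_y(j)\neq K(j)$, and let $d(y):=y+1$ if
there is no such $j$. We define the $K$-computable coloring
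\[a(y):=F_y(d(y)).\]
Now let $G$ be $I$-homogeneous for $a$ and consider
\[S:=\{j\in\IN:F_y(j)\in I\text{ for almost all }y\in G\}.\]

Suppose first that $S$ is infinite. For each $m$, every sufficiently large
$y\in G$ satisfies $F_y\rest m\in T$ and $F_y(j)\in I$ for all $j\in S$ with
$j<m$. By K\H{o}nig's lemma there is an $f\in P$ with $f(S)\subseteq I$. The set
$S$ is $\Sigma^0_2$ in $G\oplus V$ and hence c.e.\ in $(G\oplus V)'$. So it has
an infinite $(G\oplus V)'$-computable subset, and (2) holds.

Suppose now that all elements of $S$ are below $j_0$. We compute $K$ from
$G\oplus V$ by recursion, starting from the finite word $K\rest j_0$. Given
$K\rest j$ with $j\geq j_0$, we search for a $y\in G$ with
\[y\geq j,\qquad K_y\rest j=K\rest j,\qquad F_y(j)\notin I.\]
The first two conditions hold for almost all $y$, and the third holds for
infinitely many $y\in G$, since $j\notin S$. So the search succeeds. If we had
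$K_y(j)\neq K(j)$, then $d(y)=j$ and $a(y)=F_y(j)\notin I$, which is impossible
for $y\in G$. Hence $K(j)=K_y(j)$, and (1) holds.
\end{proof}

We apply this theorem to a closed set whose homogeneous sets diagonalize.
Lemmas of this kind are well known, see \cite{HJKLS08,Flo12}.

\begin{lemma}[Diagonalization]\label{lem:dnc}
For every $D$ there is a non-empty $D$-co-c.e.\ closed set $P\subseteq k^\IN$
such that every $(k-1)$-homogeneous set for $P$ computes a function that is
diagonally non-computable relative to $D$.
\end{lemma}

\begin{proof}
Choose a computable sequence $(r_e)$ with $k(1-1/k)^{r_e}\leq2^{-e-2}$. Let $P$
consist of all $f$ that satisfy the following for each $e$: if $\varphi^D_e(e)$
is the canonical index of a set with $r_e$ elements, then $f$ takes all $k$
values on this set. Then $P$ is $D$-co-c.e.\ closed. The $e$-th condition
excludes a set of uniform measure at most $2^{-e-2}$, so $P$ is non-empty. If
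$H$ is $(k-1)$-homogeneous for $P$, then the canonical index of the set of the
first $r_e$ elements of $H$ cannot be $\varphi^D_e(e)$.
\end{proof}

\begin{theorem}[High Solution Theorem]\label{thm:high}
For every $V$ there is a $V'$-computable coloring $a\in k^\IN$ such that every
infinite set $G$ on which $a$ omits a color has the following properties:
\begin{enumerate}
\item $(G\oplus V)'$ computes a function that is diagonally non-computable
relative to $V'$,
\item if $G\leqT V'$, then $(G\oplus V)'\equivT V''$.
\end{enumerate}
\end{theorem}

\begin{proof}
We take $P$ from Lemma~\ref{lem:dnc} for $D=V'$ and then $a$ from
Theorem~\ref{thm:coding}. In the first case of that theorem $(G\oplus V)'$
computes $V''$, which computes a function as required. In the second case the
lemma provides such a function. This proves (1). If $G\leqT V'$, then
$(G\oplus V)'$ is c.e.\ in $V'$, and it computes $V'$. So (2) follows from (1)
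and Fact~\ref{fact:arslanov}.
\end{proof}

For $V=\emptyset$ and $k=2$ we obtain the answer to the question from
\cite{HJKLS08}.

\begin{corollary}\label{cor:high}
There is a $\Delta^0_2$ set $A$ such that every infinite $\Delta^0_2$ subset of
$A$ or of its complement is high. In particular, no such subset is low$_2$, or
low$_m$ for any $m$.
\end{corollary}

The set $A$ is even truth-table reducible to $\emptyset'$, since $a(y)$ depends
only on $y$ and $K\rest(y+1)$. By the Limit Lemma there is also a computable
stable coloring of pairs all of whose $\Delta^0_2$ homogeneous sets are high.

Corollary~\ref{cor:high} contains the theorem of \cite{DHLS01}, because low sets
are $\Delta^0_2$. It is sharp in two respects. By \cite{HJKLS08} one cannot
replace ``high'' by ``complete'', and by \cite{CJS01} one cannot drop the
assumption that the subset is $\Delta^0_2$.

\section{A Uniform Basis Theorem}

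We turn to the upper bound. For the first jump it would be enough to build a
homogeneous set one element at a time. For higher jumps we will have to add
whole finite blocks that are prescribed by a tree, so we work in this setting
from the start.

\begin{definition}[Block trees]
A \emph{block tree over $V$} is a non-empty $V$-computable tree
$\TT\subseteq\IN^*$ together with a $V$-computable map that assigns to each
non-empty $t\in\TT$ a non-empty finite set $b(t)$, given by its canonical
index, with $\min b(t)\geq|t|$.
A set $X\subseteq\IN$ is \emph{wide} for $\TT$ if each $t\in\TT$ has a child
$t'\in\TT$ with $b(t')\subseteq X$. We call $\TT$ \emph{rich} if there is an
ultrafilter on $\IN$ all of whose members are wide.
\end{definition}

Wide sets are non-empty, and supersets of wide sets are wide. For nodes
$t\sqsubseteq t'$ we write $b(t,t')$ for the union of all $b(r)$ with
$t\sqsubset r\sqsubseteq t'$. For a path $x$ of $\TT$ we write $b(x)$ for the
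union of all blocks along $x$. Since $\min b(t)\geq|t|$, the set $b(x)$ is
infinite and uniformly computable from $x\oplus V$.

\begin{example}\label{ex:basic}
Let $\TT_0$ consist of all words $t$ with $t(j)>j$ for all $j<|t|$, and let
$b(t)$ be the singleton of the last entry of $t$. The wide sets are the
infinite sets. Any non-principal ultrafilter shows that $\TT_0$ is a rich block
tree over every $V$.
\end{example}

Let $\TT$ be a block tree over $V$. We write $t\Vdash e$ if the $e$-th machine
with oracle $t\oplus V$ halts on input $e$ within $|t|$ steps, without asking
for a value of $t$ that does not exist. This relation is $V$-computable and is
inherited by extensions of $t$. We have $e\in(x\oplus V)'$ if and only if
$t\Vdash e$ for some prefix $t$ of $x$. For $t\in\TT$ we put
\begin{align*}
C(t)&:=\{X\subseteq\IN:b(t')\subseteq X\text{ for some child $t'\in\TT$ of $t$}\},\\
O(t,e)&:=\{X\subseteq\IN:b(t,t')\subseteq X\text{ and }t'\Vdash e
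\text{ for some $t'\in\TT$ with }t\sqsubseteq t'\}.
\end{align*}
These classes are closed under supersets, and their complements are uniformly
$V$-co-c.e.\ closed. A set is wide if and only if it belongs to all $C(t)$. The
definitions immediately give the following.

\begin{lemma}[Deciding the jump]\label{lem:decide}
Suppose that $t\Vdash e$ or $X\notin O(t,e)$. Let $x$ be a path through $t$
whose blocks beyond $t$ are subsets of $X$. Then $e\in(x\oplus V)'$ if and only
if $t\Vdash e$.
\end{lemma}

The next proof uses an idea of Seetapun \cite{SS95} in the form developed in
\cite{CJS01,DJ09}: either the given coloring offers an extension that makes a
computation halt, or some low coloring shows how to prevent this. In those
constructions one has to choose an infinite color class of the low coloring at
every stage, which is a use of full closed choice. We instead let each stage
prepare for all possible sets of earlier stages at once. It is then enough to
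learn a correct choice at infinitely many stages, no matter which ones.

\begin{theorem}[Uniform Basis Theorem]\label{thm:basis}
Let $\TT$ be a rich block tree over $V$ and let $a\in k^\IN$ be
$V'$-computable. There is a non-empty $V'$-co-c.e.\ closed set
$P\subseteq k^\IN$ with the following property. Whenever $H$ is $I$-homogeneous
for $P$, there is a path $x$ of $\TT$ such that $b(x)$ is $I$-homogeneous for
$a$ and
\[(x\oplus V)'\leqT H\oplus V'.\]
An index of $P$ and the reduction are uniform in $V$, in $I$, and in indices of
$\TT$ and $a$.
\end{theorem}

\begin{proof}
With the oracle $V'$ we compute colorings $c_0,c_1,\ldots\in k^\IN$, the jumps
of the oracles $U_0:=V$ and $U_{n+1}:=U_n\oplus c_n$, and nodes $t(I,u)\in\TT$
for all $I\subseteq k$ and all finite $u\subseteq\IN$. We write
\[X(I,u):=\bigcap_{j\in u}c_j^{-1}(I),\]
where $X(I,\emptyset)=\IN$, and we let $t(I,\emptyset)$ be the root.

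At stage $n$ we define $c_n$ and the nodes $t(I,u\cup\{n\})$ for all
$I\subseteq k$ and $u\subseteq\{0,\dots,n-1\}$. With the abbreviations
$t:=t(I,u)$, $t^+:=t(I,u\cup\{n\})$ and $X^+:=X(I,u\cup\{n\})$, we will ensure:
\begin{enumerate}
\item[(a)] $t\sqsubseteq t^+$ and $b(t,t^+)\subseteq X(I,u)\cap a^{-1}(I)$,
\item[(b)] for each $e\leq n$, either $t^+\Vdash e$ or $X^+\notin O(t^+,e)$,
\item[(c)] if $X^+$ is wide, then $t^+\neq t$.
\end{enumerate}

For each of the finitely many pairs $(I,u)$ of this stage we keep a current
node $s(I,u)$, which initially is $t(I,u)$. Let $Q$ be the set of all
$c\in k^\IN$ such that, for all these pairs,
\begin{itemize}
\item $X(I,u)\cap c^{-1}(I)\notin O(s(I,u),e)$ for each $e\leq n$ with
$s(I,u)\nVdash e$, and
\item $X(I,u)\cap c^{-1}(I)\notin C(t(I,u))$ in case $s(I,u)=t(I,u)$.
\end{itemize}
This set is $U_n$-co-c.e.\ closed, so we can use $U_n'$ to decide whether it is
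empty.

If $Q$ is empty, then in particular $a\notin Q$. Hence there are a pair $(I,u)$
and a proper extension $s'\in\TT$ of $s:=s(I,u)$ with
$b(s,s')\subseteq X(I,u)\cap a^{-1}(I)$, such that either $s=t(I,u)$, or
$s'\Vdash e$ and $s\nVdash e$ for some $e\leq n$. We find such a pair and node
with $V'$, replace $s(I,u)$ by $s'$, and repeat the test with the new set $Q$.

Each pair has its node replaced at most $n+2$ times, so we eventually reach a
non-empty $Q$. By Fact~\ref{fact:low} we compute $U_{n+1}'$, and hence $c_n$,
for some $c_n\in Q$. We put $t(I,u\cup\{n\}):=s(I,u)$. Then (a) holds by the
choice of the extensions, while (b) and (c) hold since $c_n\in Q$. This
completes stage $n$.

Now we define
\[P:=\Big\{f\in k^\IN:\bigcap_{j<m}c_j^{-1}(\{f(j)\})
\text{ is wide for all }m\Big\}.\]
Given $f\rest m$ and $t\in\TT$, the oracle $U_m'$ decides whether the
intersection belongs to $C(t)$. Since $V'$ computes the $U_m'$ uniformly, $P$ is
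$V'$-co-c.e.\ closed. Let $\UU$ be an ultrafilter of wide sets. If we choose
$f(j)$ with $c_j^{-1}(\{f(j)\})\in\UU$ for each $j$, then $f\in P$. So $P$ is
non-empty.

Finally, let $H=\{h_0<h_1<\dots\}$ and $f\in P$ satisfy $f(H)\subseteq I$. We
put $u_r:=\{h_j:j<r\}$, $t_r:=t(I,u_r)$ and $X_r:=X(I,u_r)$. Each $X_r$ includes
one of the intersections in the definition of $P$ and is therefore wide. By (a)
and (c) the nodes $t_r$ are strictly increasing. They determine a path $x$ with
$a(b(x))\subseteq I$. The sets $X_r$ are decreasing, so by (a) all blocks of $x$
beyond $t_r$ are subsets of $X_r$. Since $e\leq h_e$, condition (b) at stage
$h_e$ and Lemma~\ref{lem:decide} yield
\[e\in(x\oplus V)'\iff t_{e+1}\Vdash e.\]
The right-hand side is decidable from $I$, $H$ and $V'$. All steps of the
construction are uniform.
\end{proof}

The uniformity can be expressed in the Weihrauch lattice. We use the limit map
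$\lim$ and strong Weihrauch reducibility $\leqSW$ as in \cite{BBP12}. Let
$\JD_k$ be the task from the introduction. Its input is a sequence
$p=\langle p_0,p_1,\dots\rangle$ that converges to some $a\in k^\IN$. Its output
is any pair $(i,(G\oplus p)')$ such that $G$ is $\{i\}$-homogeneous for $a$.

\begin{corollary}\label{cor:weihrauch}
$\JD_k\leqSW(\mathrm{id}\times\RC_k)\circ\lim$, where the output of $\lim$ is
read as a name of an element of $\IN^\IN\times\mathcal{A}_-(k^\IN)$.
\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:basis} to $\TT_0$ and $V=p$. A name of the pair
$(p',P)$ is uniformly computable from $p'$. So we can compute from $p$ a
sequence that converges to such a name. From $p'$ and any $(i,H)\in\RC_k(P)$ we
then compute $(x\oplus p)'$, and hence $(b(x)\oplus p)'$.
\end{proof}

\section{Higher Jumps}

To pass from one jump to the next, we replace a block tree by a new one whose
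paths decide the jumps of the paths of the old one. The construction is a
compact version of a method of Monin and Patey \cite{MP19,MP21b}, who control
iterated jumps with a Scott set and a partition regular class on each level.

\begin{proposition}[Lifting]\label{prop:lifting}
Let $\TT$ be a rich block tree over $V$. There are an oracle $W$ with
$W'\equivT V''$ and a rich block tree $\ST$ over $W$ with the following
property. For each path $y$ of $\ST$ there is a path $x$ of $\TT$ with
$b(x)=b(y)$ and $(x\oplus V)'\leqT y\oplus W$.
\end{proposition}

\begin{proof}
The notations $C(t)$, $O(t,e)$ and $\Vdash$ refer to $\TT$ throughout. Let $L$
be as in Fact~\ref{fact:scott} and let $\MM$ be the Scott set of its columns. We
write $L_j^1:=L_j$ and $L_j^0:=\IN\setminus L_j$. Consider the set of all
$f\in2^\IN$ such that $\bigcap_{j<m}L_j^{f(j)}$ is wide for $\TT$ for all $m$.
As in the previous proof, this set is non-empty because $\TT$ is rich, and it is
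$V'$-co-c.e.\ closed because $L'\equivT V'$. By Fact~\ref{fact:low}, applied to
the oracle $V'$, it has a member $f$ such that $W:=V'\oplus f$ satisfies
$W'\equivT V''$. We put
\[Y_m:=\bigcap_{j<m}L_j^{f(j)}.\]
These sets are decreasing, wide for $\TT$, and members of $\MM$. Each member of
$\MM$ includes some $Y_m$ or is disjoint from some $Y_m$.

Let $t_0$ be the root of $\TT$ and $m_0:=0$. The nodes of $\ST$ are the suitably
coded sequences $((t_1,m_1),\dots,(t_r,m_r))$ that satisfy, for all $e<r$,
\begin{enumerate}
\item[(a)] $t_{e+1}\in\TT$, $t_e\sqsubset t_{e+1}$ and $m_e\leq m_{e+1}$,
\item[(b)] $b(t_e,t_{e+1})\subseteq Y_{m_e}$,
\item[(c)] $t_{e+1}\Vdash e$ or $Y_{m_{e+1}}\notin O(t_{e+1},e)$.
\end{enumerate}
For $r\geq1$ the block of this node is $b(t_{r-1},t_r)$. It is non-empty, and
its minimum is at least $|t_{r-1}|+1\geq r$. The conditions are decidable from
$f$ and $L'$, so $\ST$ is a block tree over $W$.

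A path $y$ of $\ST$ determines the path $x:=\bigcup_r t_r$ of $\TT$, and
$b(x)=b(y)$. All blocks of $x$ beyond $t_{e+1}$ are subsets of $Y_{m_{e+1}}$. By
(c) and Lemma~\ref{lem:decide} we have $e\in(x\oplus V)'$ if and only if
$t_{e+1}\Vdash e$. Hence $(x\oplus V)'\leqT y\oplus W$.

It remains to show that $\ST$ is rich. We call a set $X$ \emph{small} if it
satisfies a condition of one of the following kinds:
\begin{enumerate}
\item[(i)] $X\cap Y_m=\emptyset$ for some $m$,
\item[(ii)] $X\notin C(t)$ for some $t\in\TT$,
\item[(iii)] $X\notin O(t,e)$ for some $t\in\TT$ and $e$ such that
$Y_m\in O(t,e)$ for all $m$.
\end{enumerate}
Each single condition is inherited by subsets and defines a class that is
co-c.e.\ closed in a member of $\MM$. No $Y_m$ is small.

Suppose that $\IN$ is the union of small sets $X_1,\dots,X_q$, and fix a
witnessing condition for each of them. The $q$-tuples of sets that cover $\IN$
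and satisfy these conditions form a non-empty class that is co-c.e.\ closed in a
member of $\MM$. Since $\MM$ is a Scott set, we can assume that
$X_1,\dots,X_q\in\MM$. No $X_j$ includes any $Y_m$, because it is small. Hence a
single $Y_m$ is disjoint from all the $X_j$, which is impossible since
$Y_m\neq\emptyset$.

So the small sets generate a proper ideal, and there is an ultrafilter $\UU$
without small members. By (i) it contains all $Y_m$. Let $X\in\UU$, and consider
a node of $\ST$ of length $e$ with $(t_e,m_e)=(t,m)$. We need a child whose
block is a subset of $X$. There are two cases.

If $Y_{m'}\notin O(t,e)$ for some $m'$, then we can assume $m'\geq m$. By (ii)
the set $X\cap Y_{m'}\in\UU$ includes the block of a child $t'$ of $t$. Then
$Y_{m'}\notin O(t',e)$, since otherwise $Y_{m'}\in O(t,e)$. So we can append
$(t',m')$.

Otherwise (iii) yields $X\cap Y_m\in O(t,e)$. So there is a $t'\sqsupseteq t$
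with $t'\Vdash e$ and $b(t,t')\subseteq X\cap Y_m$. By (ii) the node $t'$ has a
child $t''$ with $b(t'')\subseteq X\cap Y_m$, and we can append $(t'',m)$.

Thus all members of $\UU$ are wide for $\ST$.
\end{proof}

Now we can combine the upper and the lower bound.

\begin{theorem}[Jump Theorem]\label{thm:jump}
Let $n\geq1$ and let $Z$ be any oracle.
\begin{enumerate}
\item For every $Z^{(n)}$-computable coloring $a\in k^\IN$ there is a non-empty
$Z^{(n)}$-co-c.e.\ closed set $P\subseteq k^\IN$ such that, whenever $H$ is
$I$-homogeneous for $P$, some $I$-homogeneous set $G$ for $a$ satisfies
\[(G\oplus Z)^{(n)}\leqT H\oplus Z^{(n)}.\]
\item For every non-empty $Z^{(n)}$-co-c.e.\ closed set $P\subseteq k^\IN$ there
is a $Z^{(n)}$-computable coloring $a\in k^\IN$ such that, whenever $G$ is
$\ell$-homogeneous for $a$, some $\ell$-homogeneous set $H$ for $P$ satisfies
\[H\oplus Z^{(n)}\leqT(G\oplus Z)^{(n)}.\]
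\end{enumerate}
\end{theorem}

\begin{proof}
(1) We start with $V_0:=Z$ and the tree $\TT_0$ from Example~\ref{ex:basic}, and
we apply Proposition~\ref{prop:lifting} $n-1$ times. This gives rich block trees
$\TT_j$ over oracles $V_j$ for $j<n$. By induction, $V_j'\equivT Z^{(j+1)}$. In
particular, $a$ is $V_{n-1}'$-computable, and we let $P$ be the set that
Theorem~\ref{thm:basis} provides for $\TT_{n-1}$ and $a$.

If $H$ is $I$-homogeneous for $P$, then we obtain a path $x_{n-1}$ of
$\TT_{n-1}$ such that $G:=b(x_{n-1})$ is $I$-homogeneous for $a$ and
$(x_{n-1}\oplus V_{n-1})'\leqT H\oplus Z^{(n)}$. Going back through the
liftings, we obtain paths $x_j$ of $\TT_j$ with $b(x_j)=G$ and
\[(x_j\oplus V_j)'\leqT x_{j+1}\oplus V_{j+1}\qquad(j<n-1).\]
Since $G\oplus Z\leqT x_0\oplus V_0$, induction yields
$(G\oplus Z)^{(j)}\leqT x_j\oplus V_j$ for all $j<n$. Taking one more jump
proves the claim.

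(2) We apply Theorem~\ref{thm:coding} with $V:=Z^{(n-1)}$ and note that
$V'\leqT(G\oplus V)'\leqT(G\oplus Z)^{(n)}$. In the second case of that theorem
we are done. In the first case $(G\oplus V)'$ computes $V''$, hence a member of
$P$, and hence an infinite color class of this member.
\end{proof}

In particular, we can say which oracles bound the jumps of homogeneous sets.

\begin{corollary}[Jump bounds]\label{cor:bounds}
Let $n,\ell\geq1$ and $\emptyset^{(n)}\leqT D$. Then the following are
equivalent:
\begin{enumerate}
\item every $\Delta^0_{n+1}$ coloring in $k^\IN$ has an $\ell$-homogeneous set
$G$ with $G^{(n)}\leqT D$,
\item every non-empty $\emptyset^{(n)}$-co-c.e.\ closed subset of $k^\IN$ has a
$D$-computable $\ell$-homogeneous set.
\end{enumerate}
\end{corollary}

If we take $H$ to be a color class of a member of $P$ that is low relative to
$\emptyset^{(n)}$, then Theorem~\ref{thm:jump} shows that every $\Delta^0_{n+1}$
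coloring has a low$_{n+1}$ homogeneous set. This was proved for $n=1$ in
\cite{CJS01} and in general in \cite{MP21b}. There is trivially also a
$\Delta^0_{n+1}$ homogeneous set. Theorem~\ref{thm:high} with
$V=\emptyset^{(n-1)}$ shows that the two bounds cannot be combined on any level.

\begin{corollary}
For each $n\geq1$ there is a $\Delta^0_{n+1}$ coloring in $k^\IN$ all of whose
$(k-1)$-homogeneous $\Delta^0_{n+1}$ sets $G$ satisfy
$\emptyset^{(n+1)}\leqT G^{(n)}$. None of these sets is low$_{n+1}$.
\end{corollary}

\section{Jump Ideals}

The Jump Theorem holds relative to every oracle, so it can be iterated. For a
Turing ideal $\II$ we define its \emph{$n$-th jump ideal} by
\[\II^{(n)}:=\{X:X\leqT Z^{(n)}\text{ for some }Z\in\II\}.\]
We say that $\II$ \emph{satisfies} $\PH^{n+1}_2$ if, for each $Z\in\II$, every
$Z^{(n)}$-computable coloring in $2^\IN$ has a homogeneous set in $\II$. The
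ideals that satisfy $\PH^2_2$ are exactly the $\omega$-models of $\SRT^2_2$
\cite{CJS01}. We say that $\II$ \emph{satisfies} $\RWKL$ if, for each $D\in\II$,
every non-empty $D$-co-c.e.\ closed subset of $2^\IN$ has a homogeneous set in
$\II$.

\begin{theorem}[Jump ideals]\label{thm:ideals}
Let $n\geq1$ and let $\JJ$ be a countable Turing ideal. Then the following are
equivalent:
\begin{enumerate}
\item $\JJ$ contains $\emptyset^{(n)}$ and satisfies $\RWKL$,
\item $\JJ=\II^{(n)}$ for a Turing ideal $\II$ that satisfies $\PH^{n+1}_2$,
\item $\JJ=\II^{(n)}$ for a Scott set $\II$ that satisfies $\PH^{n+1}_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (2). Assume (2). Then $\emptyset^{(n)}\in\JJ$. Let $P$ be
non-empty and co-c.e.\ closed in a member of $\JJ$, and hence in $Z^{(n)}$ for
some $Z\in\II$. The coloring from Theorem~\ref{thm:jump}(2) has a homogeneous
set $G\in\II$, and $(G\oplus Z)^{(n)}\in\JJ$ computes a homogeneous set for $P$.
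This proves (1).

Now assume (1). We build a sequence $\emptyset=Z_0\leqT Z_1\leqT\dots$ with
$Z_s^{(n)}\in\JJ$ for all $s$, using steps of three kinds.
\begin{itemize}
\item Let a $Z_s^{(n)}$-computable coloring in $2^\IN$ be given. The set $P$
from Theorem~\ref{thm:jump}(1) has a homogeneous set $H\in\JJ$. We take the
resulting set $G$ and put $Z_{s+1}:=G\oplus Z_s$. Then
$Z_{s+1}^{(n)}\leqT H\oplus Z_s^{(n)}\in\JJ$.
\item Let a non-empty $Z_s$-co-c.e.\ closed subset of $2^\IN$ be given. We take
a member $c$ as in Fact~\ref{fact:low} and put $Z_{s+1}:=Z_s\oplus c$. This
leaves the degree of the jump unchanged.
\item Let $D\in\JJ$ be given. By Fact~\ref{fact:friedberg} we choose $Z_{s+1}$
above $Z_s$ with $Z_{s+1}^{(n)}\equivT D\oplus Z_s^{(n)}$.
\end{itemize}
Only countably many tasks arise at each stage, and they remain available at all
later stages. So we can arrange that each of them is eventually performed. The
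ideal generated by the $Z_s$ is then as required in (3).
\end{proof}

Every separation from $\RWKL$ that holds relative to $\emptyset^{(n)}$ thus
turns into a result about $\PH^{n+1}_2$. We give the most prominent instance.

\begin{corollary}\label{cor:separation}
For each $n\geq1$ there is a Scott set that satisfies $\PH^{n+1}_2$ and has no
member whose $n$-th jump is PA relative to $\emptyset^{(n)}$. In particular,
every $\Delta^0_{n+1}$ set has an infinite subset of it or of its complement
whose $n$-th jump is not PA relative to $\emptyset^{(n)}$.
\end{corollary}

\begin{proof}
We build a sequence $\emptyset^{(n)}=C_0\leqT C_1\leqT\dots$ of sets that are
not PA relative to $\emptyset^{(n)}$. Given a non-empty $C_s$-co-c.e.\ closed
set $P\subseteq2^\IN$, we pick any $f\in P$, take $H$ from Fact~\ref{fact:liu},
and put $C_{s+1}:=H\oplus C_s$. If every such $P$ is eventually treated, then
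the $C_s$ generate a countable ideal that satisfies $\RWKL$. Now we apply
Theorem~\ref{thm:ideals}.
\end{proof}

Every $\omega$-model of $\RT^2_2$ contains a set whose jump is PA relative to
$\emptyset'$ \cite{JS93,CJS01}. So for $n=1$ Corollary~\ref{cor:separation}
recovers the theorem of Monin and Patey \cite{MP21a} that $\SRT^2_2$ does not
imply $\RT^2_2$ in $\omega$-models. For $n\geq2$ we are not aware of an earlier
proof.

\section{Conclusions}

Table~\ref{tab:summary} places our results next to the known basis theorems.
Each line names a problem with computable input data and the exact resource
that is needed to compute the indicated jump of a solution. The first line is
the Low Basis Theorem \cite{JS72,BBP12}, and the third is due to
\cite{JS93,CJS01}. The other two lines are instances of Theorem~\ref{thm:jump}.

\begin{table}[htb]
\centering\small
\begin{tabular}{lll}
\textbf{Problem} & \textbf{Jump} & \textbf{Resource}\\\hline
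closed choice on $2^\IN$ & first & $\emptyset'$\\
$\SRT^2_2$ & first & $\emptyset'$ and Ramsey-type choice relative to it\\
$\RT^2_2$ & first & $\emptyset'$ and closed choice on $2^\IN$ relative to it\\
$\PH^{n+1}_2$ & $n$-th & $\emptyset^{(n)}$ and Ramsey-type choice relative to it
\end{tabular}
\caption{The cost of computing jumps of solutions}
\label{tab:summary}
\end{table}

For the first jump, our upper bound is a strong Weihrauch reduction. The proof
of the lower bound distinguishes whether the set $S$ in
Theorem~\ref{thm:coding} is finite, and this step is not uniform. We leave open
whether the reduction in Corollary~\ref{cor:weihrauch} can be reversed in the
Weihrauch lattice.

\end{document}
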